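\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[The weak gaussian interference channel at low SNR]{The weak gaussian interference channel at low SNR:\\ capacity boundary, corner slope and optimal codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-user gaussian interference channel with powers $P_1,P_2$ in which the second receiver sees weak interference. The capacity region is determined exactly in the half-plane $R_1\le (1-KP_2)\frac12\log(1+P_1)$, where $K$ depends only on the weak cross gain. Both $P_1$ and the other cross gain are arbitrary. Costa's noiseberg scheme is optimal there, and its on-off power control is shown to be necessary. For $P_2\le 1/K$ we also obtain the exact slope of the capacity region at Costa's corner point. The converse is a gaussian saturation theorem for a combination of entropies whose signs put it outside the forward-reverse Brascamp-Lieb theory. It rests on a new upper bound for the entropy of a sum of independent random vectors.
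\end{abstract}

\maketitle

\section{Introduction and Main Results}

We first fix notation. Random vectors take values in $\R^n$ and have finite second moments, and $X^i$ is the $i$th coordinate of $X$. The letter $Z$, with or without decorations, denotes a standard gaussian vector. We write $h$ for Shannon entropy, $I$ for mutual information, and $\|X\|:=(\EE|X|^2)^{1/2}$. Logarithms are natural. For $x\ge 0$, put
$$
C(x):=\frac12\log(1+x),\qquad \psi(x):=C(x)-\frac{x}{2(1+x)}.
$$
Thus $\psi(x)$ is the intercept of the tangent to $C$ at $x$, and
\begin{equation}\label{eq:tangent}
C(y)\le \psi(x)+\frac{y}{2(1+x)},\qquad x,y\ge0,
\end{equation}
with equality at $y=x$.

The two-user gaussian interference channel is given by
$$
Y_1=X_1+\beta X_2+Z_1,\qquad Y_2=\alpha X_1+X_2+Z_2 .
$$
We assume throughout that $a:=\alpha^2\in(0,1)$. The gain $\beta\in\R$ is arbitrary, and $\beta=0$ is known as the Z-interference channel.

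\subsection{The capacity boundary}

User $j$ encodes a message, uniform on at least $e^{nR_j}$ values and independent of the other message, into $X_j\in\R^n$ subject to $\EE|X_j|^2\le nP_j$, where $P_j>0$. Receiver $j$ must recover this message from $Y_j$.

\begin{definition}
The \emph{capacity region} $\mathcal C$ is the closure of the set of pairs $(R_1,R_2)$ for which the average error probability can be made to vanish as $n\to\infty$.
\end{definition}

Determining $\mathcal C$ is a long-standing problem, and it is one of the motivations for recent work on gaussian saturation (see the account in \cite{Liu}). For $\beta=0$, it amounts to maximizing
\begin{equation}\label{eq:functional}
h(X_1+Z)+\lambda h(\alpha X_1+X_2+Z)-\lambda h(\alpha X_1+Z)
\end{equation}
over independent $X_1,X_2$ in every dimension, subject to the power constraints. The forward-reverse Brascamp-Lieb inequalities, as developed by Courtade and Liu \cite{CL}, and the Anantharam-Jog-Nair inequality \cite{AJN} give sharp \emph{lower} bounds for entropies of sums. Here a sharp \emph{upper} bound is required. Gaussian saturation can in fact fail for functionals of this kind when the covariance of $X_2$ is prescribed \cite{Liu}.

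The region $\mathcal C$ is known when both cross gains are strong \cite{HK,Sato81}, and it is always known to within half a bit \cite{ETW}. The sum capacity is known for the Z-interference channel \cite{Sato78,Costa85} and in the mixed and noisy-interference regimes \cite{AV,MK,SKC}. Polyanskiy and Wu \cite{PW} confirmed the corner point proposed by Costa \cite{Costa85},
\begin{equation}\label{eq:corner}
(R_1,R_2)=\Big(C\Big(\frac{aP_1}{1+P_2}\Big),\,C(P_2)\Big).
\end{equation}
Gohari and Nair \cite{GN} then showed that this point maximizes $R_1+\lambda R_2$ for some finite $\lambda$. The boundary beyond \eqref{eq:corner}, and even its slope there, are recorded as open problems in \cite{Liu}. (The recent preprint \cite{Cioffi} asserts that gaussian signaling suffices for all linear gaussian multiuser channels. We make no use of that assertion.)

For the Z-interference channel, the natural candidate is Costa's \emph{noiseberg} region \cite{Costa11}, which equals the Han-Kobayashi region with gaussian inputs and power control \cite{CGNN}. We need only a one-parameter family of these schemes. For $\theta\in[0,1)$, define
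\begin{equation}\label{eq:parameters}
q:=\frac{P_2}{1-\theta},\qquad
w:=\min\Big\{a+\frac{aP_1}{\theta},\ 1+aP_1+P_2-(1-a)\theta\Big\},\qquad
\ell:=\max\{w,1+q\},
\end{equation}
where $aP_1/0=+\infty$. Then $w>a$, and $w$ solves the water-filling equation
\begin{equation}\label{eq:water}
\theta(w-a)+(1-\theta)(\ell-1-q)=aP_1 .
\end{equation}
For a fraction $\theta$ of the time, user 2 is silent and user 1 transmits with power $w/a-1$. For the remaining time, user 2 transmits with power $q$, while user 1 sends a codeword of power $(\ell-1-q)/a$ that both receivers decode. The resulting rates are
$$
R_1(\theta):=\frac{\theta}{2}\log\frac{w}{a}+\frac{1-\theta}{2}\log\frac{\ell}{1+q},
\qquad R_2(\theta):=(1-\theta)C(q).
$$
Set
$$
\mathcal N:=\bigcup_{0\le\theta<1}[0,R_1(\theta)]\times[0,R_2(\theta)],
\qquad K:=\frac{10^3}{a^2(1-a)^2}.
$$
Our main result is a matching converse.

\begin{theorem}[Capacity boundary]\label{thm:main}
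For all $\beta\in\R$ and $P_1,P_2>0$, the regions $\mathcal C$ and $\mathcal N$ coincide in the half-plane
\begin{equation}\label{eq:halfplane}
R_1\le(1-KP_2)\,C(P_1).
\end{equation}
\end{theorem}

Every achievable pair has $R_1\le C(P_1)$, so the theorem covers all but a fraction $KP_2$ of the range of $R_1$. If also $0<|\beta|<1$, it applies with the users exchanged. The part of $\mathcal C$ left undetermined then lies in a box at $(C(P_1),C(P_2))$ with sides $O(P_1P_2)$.

\begin{remark}
We do not determine the whole capacity region. Theorem \ref{thm:main} is empty for $P_2>1/K$, and the constant $10^3$ has not been optimized.

The order $P_2$ of the excluded strip cannot be improved, however. Fix $a$ and $P_1$, and take $\beta=0$ and $P_2\le1$. Tangent-line bounds give $R_1(\theta)\le C(P_1)-c(1-\theta)$, where $c=\psi(P_1)-\psi((a+aP_1-1)_+)>0$. Hence $R_1(\theta)\ge C(P_1)-\delta P_2$ forces $q\ge c/\delta$. For small $\delta$, the rate $R_2(\theta)=P_2C(q)/q$ is then less than $C(P_2/(1+aP_1))$. The latter rate is achievable together with $R_1=C(P_1)$, by treating interference as noise.
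\end{remark}

The next result shows that, at low SNR, the slope which Costa and Nair \cite{CN} computed for gaussian signaling is the slope of the capacity region.

\begin{theorem}[Slope at Costa's corner]\label{thm:slope}
If $P_2\le1/K$, then the point \eqref{eq:corner} maximizes $R_1+\lambda R_2$ over $\mathcal C$ if and only if
$$
\lambda\ \ge\ \lambda_*:=1+\frac{\log\frac1a-\frac{1-a}{1+aP_1+P_2}}{\log(1+P_2)-\frac{P_2}{1+P_2}} .
$$
\end{theorem}

The silent band is a feature of every optimal code, whether or not it is built from gaussian ensembles.

\begin{theorem}[Structure of optimal codes]\label{thm:structure}
Let $\theta\in(0,1)$ be such that $R_1(\theta)$ satisfies \eqref{eq:halfplane}. Consider any sequence of codes with vanishing error probability and rates tending to $(R_1(\theta),R_2(\theta))$. Then the empirical distribution of the eigenvalues of $\Cov(X_2)$ converges weakly to $\theta\delta_0+(1-\theta)\delta_q$.
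\end{theorem}

\subsection{An entropy inequality}

Suppose a signal $W$ is observed through gaussian noise and an independent interferer $X$. The following inequality says that whatever part of $X$ cannot be recovered from $X+Z$ must cost information about $W$. Define
$$
g(t):=\frac{t}{4(1+t)^{3/2}},\qquad
\nu(m,v):=m-m^2-\frac{m^2}{v}\quad\text{for }0\le m\le\frac{v}{1+v},
$$
with $\nu(0,0):=0$.

\begin{theorem}\label{thm:entropy}
Let $X,W,Z$ be independent and centered, with $\Cov(W)=\operatorname{diag}(t_1,\dots,t_n)$. Put
$$
v_i:=\EE (X^i)^2,\qquad m_i:=\EE\big(X^i-\EE[X^i\mid X+Z]\big)^2 .
$$
Then, for every $0\le\eta\le1/8$,
\begin{equation}\label{eq:entropy}
h(X+W+Z)-h(X+Z)\le\sum_{i=1}^n\Big(C(t_i)-\eta\, g(t_i)\,m_i+3\eta^4\,\nu(m_i,v_i)\Big).
\end{equation}
\end{theorem}

Linear estimation gives $m_i\le v_i/(1+v_i)$, so the right side is defined. The error term $\nu$ vanishes when $X^i$ can be recovered exactly, and also when linear estimation is optimal. These are precisely the two situations that occur in the scheme above.

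\begin{example}\label{ex:isotropic}
Suppose $\Cov(W)=t\id$ with $t\le1$. Taking $\eta=t^{1/3}/8$ and using $\nu(m,v)\le m$, we get
$$
I(W;X+W+Z)\le nC(t)-\frac{t^{4/3}}{100}\,\big\|X-\EE[X\mid X+Z]\big\|^2 .
$$
\end{example}

What matters in this example is that the exponent is less than $2$. The weight $\lambda$ on our part of the boundary is of order $q^{-2}$. A loss of order $q^2$ would thus give a finite slope, but would leave no room to identify it. The exponent $2$ is what one gets by transporting all of $W+Z$ to a gaussian vector. We transport only a component of amplitude $\eta$, so that the useful term is of order $\eta$ while the harmful term is of order $\eta^2$.

\subsection{Outline of the paper}
Section \ref{sec:boundary} deduces Theorems \ref{thm:main}, \ref{thm:slope} and \ref{thm:structure} from Theorem \ref{thm:entropy}, which is proved in Section \ref{sec:entropy}. Section \ref{sec:connections} relates the argument to earlier work. The standard facts we use are stated in Appendix \ref{app:facts}.

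\section{The Capacity Boundary}\label{sec:boundary}

Given $\theta$ and the quantities \eqref{eq:parameters}, put
$$
\tau:=1-\frac{a}{\min\{w,1\}}\in(0,1-a].
$$
We call $\theta$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
q\le10^{-3}a^2(1-a)\,\tau .
\end{equation}
Define $\Lambda,u,\lambda,\mu$ by
\begin{equation}\label{eq:multipliers}
\Lambda:=\psi(w/a-1)=u\,\psi(q)+\psi(\ell-1),\qquad \lambda:=1+u,\qquad
\mu:=\frac{u}{2(1+q)}+\frac1{2\ell}.
\end{equation}
The choice of $u$ gives the two bands of the scheme the same Lagrangian value $\Lambda$. Finally, let
$$
B(t):=\psi(q)+\frac{t}{2(1+q)}-C(t),\qquad
\Delta(t):=\begin{cases}uqt/50,&0\le t\le q/4,\\ uB(t)/2,&t>q/4.\end{cases}
$$
When $u>0$, the function $\Delta$ is nonnegative and grows linearly at infinity. It is bounded away from zero outside any neighborhood of $\{0,q\}$.

\subsection{Proof of Theorems \ref{thm:main}, \ref{thm:slope} and \ref{thm:structure}}

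All three theorems follow from the next proposition, which is proved in Section \ref{sec:proofProp}.

\begin{proposition}[Gaussian saturation]\label{prop:saturation}
If $\theta$ is admissible, then $\lambda\ge10^6$. Moreover, for all independent $X_1,X_2,Z$ in $\R^n$,
\begin{equation}\label{eq:saturation}
I(X_1;X_1+Z)+\lambda I(X_2;\alpha X_1+X_2+Z)\le n\Lambda+\frac{a}{2w}\EE|X_1|^2+\sum_{i=1}^n\big(\mu t_i-\Delta(t_i)\big),
\end{equation}
where $t_1,\dots,t_n$ are the eigenvalues of $\Cov(X_2)$.
\end{proposition}

Equality holds for $X_1\sim N(0,(w/a-1)\id)$ and $X_2=0$. If $w\le1+q$, it also holds for $X_1=0$ and $X_2\sim N(0,q\id)$.

To apply the proposition, note that
$$
R_1(\theta)+\lambda R_2(\theta)=\theta\, C(w/a-1)+(1-\theta)\big(C(\ell-1)+uC(q)\big)=\Lambda+\frac{aP_1}{2w}+\mu P_2 .
$$
The second equality uses the equality case of \eqref{eq:tangent}, the identity \eqref{eq:water}, and the fact that $\ell=w$ whenever $\ell-1-q\ne0$. Now consider codes of rates $(R_1,R_2)$ with vanishing error probability. Fano's inequality (Proposition \ref{app:fano}) and \eqref{eq:saturation} give, for admissible $\theta$,
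\begin{equation}\label{eq:support}
R_1+\lambda R_2+\frac1n\sum_{i=1}^n\Delta(t_i)+\mu\Big(P_2-\frac1n\sum_{i=1}^n t_i\Big)\le R_1(\theta)+\lambda R_2(\theta)+o(1).
\end{equation}
The last two terms on the left are nonnegative. Hence $R_1+\lambda R_2\le R_1(\theta)+\lambda R_2(\theta)$ on $\mathcal C$.

\begin{lemma}\label{lem:admissible}
If $\theta\in(0,1)$ and $R_1(\theta)$ satisfies \eqref{eq:halfplane}, then $\theta$ is admissible.
\end{lemma}
\begin{proof}
Water-filling is the best way to divide the power of user 1 between the two bands, so $R_1(\theta)\ge\theta C(P_1/\theta)$. Therefore
$$
KP_2\,C(P_1)\le C(P_1)-\theta C(P_1/\theta)=\int_0^{P_1}\frac{(1-\theta)x\,dx}{2(1+x)(\theta+x)}\le(1-\theta)\frac{P_1}{\theta+P_1}\,C(P_1).
$$
If $w\le1$, then $\ell=1+q$, and \eqref{eq:water} gives $P_1/(\theta+P_1)=\tau$. If $w>1$, then $\tau=1-a$. In both cases $P_1/(\theta+P_1)\le\tau/(1-a)$. Thus $Kq\le\tau/(1-a)$, which is \eqref{eq:admissible}.
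\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first recall why $\mathcal N\subseteq\mathcal C$. Use independent gaussian codebooks in the two bands. The power constraints hold by \eqref{eq:parameters} and \eqref{eq:water}. In the shared band, the rates $\frac12\log\frac{\ell}{1+q}$ and $C(q)$ form a vertex of the multiple-access region of receiver 2, so that receiver decodes both codewords. If $|\beta|\le1$, receiver 1 decodes its own codeword by treating $X_2$ as noise, since it sees more signal and no more noise than receiver 2 does. If $|\beta|>1$, its multiple-access region contains that of receiver 2, and it decodes both codewords.

For the converse, let $(R_1,R_2)\in\mathcal C$ satisfy \eqref{eq:halfplane}. Since $R_2\le C(P_2)=R_2(0)$, the pair belongs to $\mathcal N$ if $R_1\le R_1(0)$. Suppose instead that $R_1>R_1(0)$. The function $R_1(\cdot)$ is continuous on $[0,1)$, and $R_1(\theta)\ge\theta C(P_1/\theta)\to C(P_1)>R_1$ as $\theta\to1$. So $R_1=R_1(\theta)$ for some $\theta\in(0,1)$. This $\theta$ is admissible by Lemma \ref{lem:admissible}, and \eqref{eq:support} yields $R_2\le R_2(\theta)$.
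\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slope}]
At $\theta=0$ we have $q=P_2$, $w=\ell=1+aP_1+P_2$ and $\tau=1-a$. Hence $\theta=0$ is admissible, the point $(R_1(0),R_2(0))$ is \eqref{eq:corner}, and \eqref{eq:multipliers} gives the weight $\lambda_*$. By \eqref{eq:support}, the corner is optimal for this weight. It also maximizes $R_2$, so it is optimal for all larger weights.

For small $\theta$ we still have $\ell=w$, and so
$$
R_1(\theta)+R_2(\theta)=\frac12\log\big(1+aP_1+P_2-(1-a)\theta\big)+\frac\theta2\log\frac1a .
$$
Also $R_2'(0)=-\psi(P_2)$. It follows that $R_1'(0)+\lambda R_2'(0)=(\lambda_*-\lambda)\psi(P_2)$ for any weight $\lambda$. This is positive when $\lambda<\lambda_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Let $\rho_n$ be the empirical distribution of the $t_i$. By Lemma \ref{lem:admissible} and \eqref{eq:support},
$$
\int\Delta\,d\rho_n\to0\qquad\text{and}\qquad\int t\,d\rho_n\to P_2 .
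$$
The first limit shows that the mass and the first moment of $\rho_n$ outside any neighborhood of $\{0,q\}$ tend to zero. The second then forces the mass near $q$ to tend to $P_2/q=1-\theta$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:saturation}}\label{sec:proofProp}

Fix an admissible $\theta$, and note that $q\le10^{-3}$. Put
$$
\kappa:=\frac1a-1,\qquad \omega:=\frac\tau a=\frac1a-\frac1{\min\{w,1\}}\in(0,\kappa],\qquad \zeta:=\frac{1-a}{2}\le\frac\kappa2 .
$$
We first choose the parameter $\eta$. Theorem \ref{thm:entropy} then reduces the proposition to an inequality in three real variables.

\subsubsection{Choice of $\eta$}

\begin{lemma}\label{lem:eta}
We have $\lambda\ge10^6a^{-4}(1-a)^{-2}$. If $\eta>0$ is defined by $3u\eta^4=\zeta$, then
\begin{equation}\label{eq:eta}
\eta\le\frac18,\qquad u\eta q\ge20\,\omega,\qquad 1-\frac1\ell\le\frac{uq}{5}.
\end{equation}
\end{lemma}
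\begin{proof}
Since $\psi(0)=0$ and $\psi'(x)=x/(2(1+x)^2)$, the function $\psi$ is increasing and
$$
\frac{x^2}{4(1+x)^2}\le\psi(x)\le\frac{x^2}{4}.
$$
In particular $\psi(\ell-1)\le\psi(q)+\psi((w-1)_+)$. For $w\ge1$, the difference
$$
\psi(w/a-1)-\psi(w-1)=\frac12\Big(\log\frac1a-\frac{1-a}{w}\Big)
$$
increases with $w$. Hence \eqref{eq:multipliers} gives
$$
\lambda\psi(q)\ge\psi(w/a-1)-\psi((w-1)_+)\ge\psi\Big(\frac{\min\{w,1\}}{a}-1\Big)\ge\frac{\tau^2}{4}.
$$
So $\lambda q^2\ge\tau^2$, and the bound on $\lambda$ follows from \eqref{eq:admissible}. In particular, $u\ge0.999\lambda$ and $\eta=((1-a)/(6u))^{1/4}\le1/8$. Using $q\ge a\omega/\sqrt\lambda$, we get
$$
\frac{u\eta q}{\omega}\ge0.999\,a\Big(\frac{(1-a)\lambda}{6}\Big)^{1/4}\ge0.999\Big(\frac{10^6}{6}\Big)^{1/4}>20 .
$$
If $\ell=1+q$, then $1-1/\ell\le q\le uq/5$. Otherwise $w>1$ and $\tau=1-a$, so that $uq\ge0.999(1-a)\sqrt\lambda\ge5$.
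\end{proof}

\subsubsection{Reduction to one dimension}

Mutual information is unchanged by translations and by a common rotation. We may therefore assume that $X:=\alpha X_1$ and $W:=X_2$ are centered and that $\Cov(W)$ is diagonal. Adopt the notation of Theorem \ref{thm:entropy}, and write $S:=X+Z$ and $Y:=X+W+Z$.

Let $S':=\sqrt\kappa\,X+Z'$, with independent noise. The two observations $S,S'$ have total signal-to-noise ratio $1+\kappa=1/a$, so
$$
I(X_1;X_1+Z)=I(X;S)+I(X;S'\mid S).
$$
By Proposition \ref{app:maxent},
\begin{align*}
I(X;S)&=h(Y)-h(Z)-I(W;Y)\le\sum_iC(v_i+t_i)-I(W;Y),\\
I(X;S'\mid S)&\le h\big(S'-\sqrt\kappa\,\EE[X\mid S]\big)-h(Z')\le\sum_iC(\kappa m_i).
\end{align*}
The left side of \eqref{eq:saturation} is thus at most $\sum_i\big(C(v_i+t_i)+C(\kappa m_i)\big)+uI(W;Y)$. We bound $I(W;Y)=h(Y)-h(S)$ by Theorem \ref{thm:entropy}, with $\eta$ as in Lemma \ref{lem:eta}. Since $\sum_iv_i=a\EE|X_1|^2$, it remains only to prove the following lemma.

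\subsubsection{The scalar inequality}

\begin{lemma}\label{lem:scalar}
For $v,t\ge0$ and $0\le m\le v/(1+v)$, define
$$
L:=C(v+t)+C(\kappa m)+\zeta\,\nu(m,v)+u\big(C(t)-\eta g(t)m\big)-\frac{v}{2w}-\mu t .
$$
Then $L\le\Lambda-\Delta(t)$.
\end{lemma}
\begin{proof}
We derive two bounds, one adapted to each band. The first is
\begin{equation}\label{eq:shared}
L-\Lambda\le\big(\omega-u\eta g(t)\big)m-uB(t).
\end{equation}
To see this, apply \eqref{eq:tangent} to $C(v+t)$ with $x=\ell-1$. By \eqref{eq:multipliers},
$$
L-\Lambda\le-uB(t)-u\eta g(t)m+\frac{\kappa m}{2}+\zeta\nu-\frac v2\Big(\frac1w-\frac1\ell\Big).
$$
Here $1/w-1/\ell\ge1/\min\{w,1\}-1=\kappa-\omega$. Also $0\le\nu\le\min\{m,v-m\}$, so that
$$
\zeta\nu\le\frac{\kappa\nu}{2}\le\frac{\omega m}{2}+\frac{(\kappa-\omega)(v-m)}{2}.
$$
Substituting these two estimates gives \eqref{eq:shared}.

The second bound is
\begin{equation}\label{eq:silent}
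L-\Lambda\le u\big(0.6\,qt-\eta g(t)m\big).
\end{equation}
Put $\bar m:=v/(1+v)$. For $v>0$ we have $\nu=m(1-m/\bar m)$. The derivative of $C(\kappa m)+\zeta\nu$ in $m\in[0,\bar m]$ is therefore at least $\kappa/(2(1+\kappa))-\zeta=0$. Hence, for every $v\ge0$,
$$
C(v)+C(\kappa m)+\zeta\nu\le C(v)+C(\kappa\bar m)=C(v/a)\le\Lambda+\frac{v}{2w},
$$
where the last step is \eqref{eq:tangent}. Since $C(v+t)\le C(v)+t/2$ and $C(t)\le t/2$, it follows that
$$
L-\Lambda\le\frac t2\Big(1-\frac1\ell\Big)+\frac{uqt}{2}-u\eta g(t)m .
$$
The last inequality in \eqref{eq:eta} now gives \eqref{eq:silent}. We finish by distinguishing three ranges of $t$.

\emph{Case 1: $t\le q/4$.} Here $g(t)\ge t/4.01$. If $m\ge2.5q/\eta$, then $\eta g(t)m\ge0.62\,qt$, and \eqref{eq:silent} gives the claim. If $m<2.5q/\eta$, then $\omega m\le uq^2/8$ by \eqref{eq:eta}. Taylor's theorem gives
$$
B(t)\ge\frac{(q-t)^2}{4(1+q)^2}\ge0.14\,q^2 .
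$$
So \eqref{eq:shared} yields $L-\Lambda\le-0.015\,uq^2\le-\Delta(t)$.

\emph{Case 2: $q/4<t\le2$.} The function $g$ is increasing on $[0,2]$, so $u\eta g(t)\ge u\eta q/17\ge\omega$. By \eqref{eq:shared}, $L-\Lambda\le-uB(t)$.

\emph{Case 3: $t>2$.} Here $B(t)\ge B(2)>0.4$, while $\omega m\le1/a\le u/5$. By \eqref{eq:shared}, $L-\Lambda\le-uB(t)/2$.
\end{proof}

\section{Proof of Theorem \ref{thm:entropy}}\label{sec:entropy}

Write $Q:=\Cov(W)$, $N:=W+Z$ and $Y:=X+N$. The left side of \eqref{eq:entropy} equals $I(W;Y)$. Define
$$
D:=\sum_iC(t_i)-I(W;W+Z)\ge0,
$$
which is the relative entropy of $N$ with respect to the gaussian of the same covariance. By data processing,
\begin{equation}\label{eq:first}
I(W;Y)\le\sum_iC(t_i)-D .
\end{equation}
This is effective when $N$ is far from gaussian. We will prove a complementary bound in which $D$ appears with the opposite sign, and then average the two.

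\subsection{A bound by resampling}

Let $\hat x(s):=\EE[X\mid X+Z=s]$, and let $M$ be the covariance of the error $e:=\hat x(X+Z)-X$. Then $M_{ii}=m_i$. Also $0\le M\le\id$, because $e=Z-\EE[Z\mid X+Z]$. Averaging the error over $X$ defines the vector field
$$
\varphi(z):=\EE[\hat x(X+z)-X],\qquad z\in\R^n .
$$

\begin{lemma}\label{lem:phi}
Write $\varphi(z)=Mz+\varphi_\perp(z)$. Each coordinate of $\varphi_\perp(Z)$ is orthogonal to all affine functions of $Z$, and
$$
\|\varphi_\perp(Z)\|^2\le V:=\sum_i\nu(m_i,v_i).
$$
\end{lemma}
\begin{proof}
We have $\varphi(Z)=\EE[e\mid Z]$. Since $e$ is orthogonal to all square-integrable functions of $X+Z$,
$$
\EE e=0,\qquad \EE[eX^{\mathsf T}]=-M,\qquad \EE[eZ^{\mathsf T}]=M .
$$
This proves the first claim. Next, $Z^i$, $\varphi_\perp^i(Z)$ and $X^i$ are mutually orthogonal, because $X$ is centered and independent of $Z$. Bessel's inequality for $e^i$ gives
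$$
m_i\ge m_i^2+\EE\,\varphi_\perp^i(Z)^2+\frac{m_i^2}{v_i},
$$
where the last term is omitted if $v_i=0$. Sum over $i$.
\end{proof}

\begin{lemma}\label{lem:resampling}
Put $H:=(\id+Q)^{-1}$. For every coupling of $N$ with a standard gaussian vector $\tilde Z$,
$$
I(W;Y)\le\sum_iC(t_i)-\EE\big\langle H(N-\tilde Z),\varphi(\tilde Z)\big\rangle .
$$
\end{lemma}
\begin{proof}
Take the pair $(N,\tilde Z)$ independent of $X$, and let $\tilde S:=X+\tilde Z$. Draw $X'$ from the conditional law of $X$ given $\tilde S$, using fresh randomness. Then $Y\to\tilde S\to X'$ is a Markov chain, and $(X',\tilde S)$ has the same law as $(X,X+Z)$. Hence
$$
h(Y)=I(X';Y)+h(Y\mid X')\le I(X;X+Z)+h(Y-X').
$$
Equivalently, $I(W;Y)\le h(Y-X')-h(Z)$.

The vectors $X$ and $X'$ are i.i.d.\ given $\tilde S$, so $\EE(X'^i-X^i)^2=2m_i$. Independence of $X$ and $(N,\tilde Z)$ gives $\EE[X'-X\mid N,\tilde Z]=\varphi(\tilde Z)$. Finally, $\EE[\tilde Z^i\varphi^i(\tilde Z)]=m_i$ by Lemma \ref{lem:phi}. Since $Y-X'=N-(X'-X)$, we obtain
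$$
\EE(Y^i-X'^i)^2=1+t_i-2\,\EE\big[(N^i-\tilde Z^i)\varphi^i(\tilde Z)\big].
$$
Now apply Proposition \ref{app:maxent}, and bound each logarithm by its tangent at $1+t_i$.
\end{proof}

\subsection{Construction of the coupling}

\begin{lemma}\label{lem:coupling}
For $0\le\eta\le1/8$, there is a coupling of $N$ with a standard gaussian vector $\tilde Z$ such that
$$
\EE\big\langle H(N-\tilde Z),\varphi(\tilde Z)\big\rangle\ge2\eta\sum_ig(t_i)m_i-D-6\eta^4V .
$$
\end{lemma}
\begin{proof}
Let $W,Z',Z''$ be independent.

\emph{Step 1: A nearly gaussian observation of $W$.} For $0<s\le1$, define
$$
\Omega_s:=(\id+sQ)^{1/2},\qquad U_s:=\Omega_s^{-1}(\sqrt s\,W+Z'),\qquad r_s:=\EE[W\mid U_s]-\sqrt s\,Q\Omega_s^{-1}U_s .
$$
The vector $U_s$ has identity covariance. The vector $r_s$ is the difference between the optimal and the optimal linear estimates of $W$. In particular, $\EE[r_sU_s^{\mathsf T}]=0$ and
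$$
\|r_s\|^2=\sum_i\frac{t_i}{1+st_i}-\big\|W-\EE[W\mid U_s]\big\|^2 .
$$
By Proposition \ref{app:immse}, the relative entropy of $U_s$ with respect to the standard gaussian is
$$
\sum_iC(st_i)-I(W;U_s)=\frac12\int_0^s\|r_\sigma\|^2\,d\sigma .
$$
This is nondecreasing in $s$ and equals $D$ at $s=1$. We may therefore fix $s\in[1/2,1]$ with $\|r_s\|^2\le4D$. We drop the subscript $s$ from now on.

Let $G$ be the image of $U$ under the optimal transport map to the standard gaussian, and put $\varepsilon:=U-G$. By Proposition \ref{app:transport}, $\|\varepsilon\|^2\le2D$.

For orthogonal $O$, the pair $(U,OG)$ is a competing coupling. So $\Tr(O\,\EE[GU^{\mathsf T}])$ is maximal at $O=\id$, which implies that $\EE[GU^{\mathsf T}]$ is symmetric. As $U$ and $G$ both have identity covariance,
\begin{equation}\label{eq:secondorder}
\EE[\varepsilon G^{\mathsf T}]=-\tfrac12\EE[\varepsilon\varepsilon^{\mathsf T}],\qquad \EE[rG^{\mathsf T}]=-\EE[r\varepsilon^{\mathsf T}].
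\end{equation}

\emph{Step 2: The coupling.} Set
$$
N:=W+\eta Z'+\sqrt{1-\eta^2}\,Z'',\qquad \tilde Z:=\eta G+\sqrt{1-\eta^2}\,Z'' .
$$
These vectors have the required laws. Using $Z'=\Omega U-\sqrt s\,W$, we find
$$
\EE[N-\tilde Z\mid U,Z'']=AU-\eta G+(1-\eta\sqrt s)\,r=(A-\eta\id)G+\xi,
$$
where
$$
A:=(\sqrt s\,Q+\eta\id)\,\Omega^{-1},\qquad \xi:=A\varepsilon+(1-\eta\sqrt s)\,r .
$$
This conditional mean is a function of $U$ alone. The vector $\tilde Z$ is a function of $(U,Z'')$, and
$$
\EE[\varphi(\tilde Z)\mid U]=\eta MG+T_\eta\varphi_\perp(G),
$$
where $T_\eta$ is the Mehler operator of Proposition \ref{app:mehler}. The last term is orthogonal to linear functions of $G$. Consequently,
\begin{equation}\label{eq:three}
\EE\big\langle H(N-\tilde Z),\varphi(\tilde Z)\big\rangle
=\eta\Tr\big(H(A-\eta\id)M\big)+\eta\,\EE\langle H\xi,MG\rangle+\EE\langle H\xi,T_\eta\varphi_\perp(G)\rangle .
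\end{equation}

\emph{Step 3: Estimates.} The matrices $H$ and $A$ are diagonal, with $0\le H\le\id$ and $0\le HA\le\id$. Since $\sqrt{1+st_i}\le1+st_i/2$ and $1/2\le s\le1$,
$$
A_{ii}-\eta\ge\frac{(1-\eta/2)\sqrt s\,t_i}{\sqrt{1+st_i}}\ge\frac{15}{16}\,\frac{t_i}{\sqrt{2+t_i}}\ge\frac{t_i}{2\sqrt{1+t_i}} .
$$
So the first term of \eqref{eq:three} is at least $2\eta\sum_ig(t_i)m_i$.

For the second term, \eqref{eq:secondorder} and $0\le M\le\id$ give
$$
\big|\EE\langle H\xi,MG\rangle\big|\le\tfrac12\|\varepsilon\|^2+\|r\|\,\|\varepsilon\|\le(1+2\sqrt2)D .
$$
As $\eta\le1/8$, this term is at least $-D/2$.

For the third term, we have $\|H\xi\|\le\|\varepsilon\|+\|r\|\le(2+\sqrt2)\sqrt D$. Lemma \ref{lem:phi} and Proposition \ref{app:mehler} give $\|T_\eta\varphi_\perp(G)\|\le\eta^2\sqrt V$. Its absolute value is thus at most
$$
(2+\sqrt2)\,\eta^2\sqrt{DV}\le\frac D2+6\eta^4V .
$$
Adding the three estimates proves the lemma.
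\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Lemmas \ref{lem:resampling} and \ref{lem:coupling} give
$$
I(W;Y)\le\sum_iC(t_i)-2\eta\sum_ig(t_i)m_i+D+6\eta^4V .
$$
The average of this inequality and \eqref{eq:first} is \eqref{eq:entropy}.
\end{proof}

\section{Connections to Other Entropy Inequalities}\label{sec:connections}

\subsection{Forward-reverse Brascamp-Lieb inequalities}
In entropic form, these inequalities bound entropies of linear images from below after a favorable choice of coupling \cite{CL}. Lemma \ref{lem:resampling} also leaves a coupling to be chosen, but it gives an upper bound. A second difference is that \eqref{eq:saturation} is saturated in two distinct ways, with user 2 silent or transmitting at power $q$. The capacity boundary arises by mixing the two, and Theorem \ref{thm:structure} shows that no intermediate power is useful.

\subsection{Wasserstein continuity of entropy}
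The use of Talagrand's inequality to compare the output of a good code with a gaussian vector, in a converse for the interference channel, is due to Polyanskiy and Wu \cite{PW}. Their continuity estimate has an error of order $\sqrt{nD}$, which suffices to locate the corner \eqref{eq:corner}. The corresponding error in \eqref{eq:three} is of order $\eta^2\sqrt{VD}$. The factor $V$ vanishes on both bands, and this is what makes an exact converse possible. The first step of Lemma \ref{lem:resampling} is the usual argument for Shannon's lower bound in rate-distortion theory.

\subsection{Non-gaussian perturbations}
Hermite expansions were brought to gaussian networks by Abbe and Zheng \cite{AZ}, who used them to improve on gaussian inputs. Liu \cite{Liu} used related perturbations to disprove a saturation conjecture of Costa, Nair, Ng and Wang \cite{CNNW}, in which the covariance of $X_2$ is constrained. He also showed that gaussian optimizers lie in the stable regime once power control is allowed. Proposition \ref{prop:saturation} gives global optimality in every dimension, for the weights covered here.

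\appendix
\section{Standard Facts}\label{app:facts}

We state the results used above. The first two, and the capacity region of the gaussian multiple-access channel, can be found in \cite{EK}.

\begin{proposition}[Maximum entropy]\label{app:maxent}
For any random vector $Y$, we have $h(Y)-h(Z)\le\frac12\sum_i\log\EE(Y^i)^2$.
\end{proposition}

\begin{proposition}[Fano's inequality]\label{app:fano}
Codes of bounded rates $(R_1,R_2)$ with vanishing error probability satisfy
$$
nR_1\le I(X_1;Y_1\mid X_2)+o(n)=I(X_1;X_1+Z)+o(n),\qquad nR_2\le I(X_2;Y_2)+o(n).
$$
\end{proposition}

\begin{proposition}[I-MMSE formula \cite{GSV}]\label{app:immse}
For $W$ independent of $Z$ and $s\ge0$,
$$
I(W;\sqrt s\,W+Z)=\frac12\int_0^s\big\|W-\EE[W\mid\sqrt\sigma\,W+Z]\big\|^2\,d\sigma .
$$
\end{proposition}

\begin{proposition}[Brenier \cite{Brenier}; Talagrand \cite{Talagrand}]\label{app:transport}
Let $U$ have relative entropy $d<\infty$ with respect to the standard gaussian measure. Among couplings of $U$ with a standard gaussian vector $G$, the minimum of $\|U-G\|$ is attained with $G$ a function of $U$. The minimizer satisfies $\|U-G\|^2\le2d$.
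\end{proposition}

\begin{proposition}[Mehler's formula]\label{app:mehler}
For $0\le\eta\le1$, the operator $T_\eta f(x):=\EE f(\eta x+\sqrt{1-\eta^2}\,Z)$ multiplies Hermite polynomials of total degree $k$ by $\eta^k$. In particular, if $f(Z)$ is square-integrable and orthogonal to affine functions of $Z$, then so is $T_\eta f(Z)$, and $\|T_\eta f(Z)\|\le\eta^2\|f(Z)\|$.
\end{proposition}

\end{document}
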